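\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}

\title[Exceptional Dehn surgeries at distance seven and eight]
{Exceptional Dehn surgeries\\ at distance seven and eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Thurston proved that a cusped hyperbolic 3-manifold remains hyperbolic under almost every Dehn filling. Throughout this paper, $M$ is a compact orientable 3-manifold whose boundary is a torus and whose interior has a complete hyperbolic metric of finite volume. A slope $s$ on $\partial M$ is {\sl exceptional} if the filling $M(s)$ is not hyperbolic. Lackenby and Meyerhoff \cite{LM} showed that $M$ has at most $10$ exceptional slopes, and that any two of them have intersection number $\Delta(s_1,s_2)\le 8$.

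Very few examples come close to these bounds. Gordon \cite{Gor1} conjectured that $\Delta(s_1,s_2)\le 5$ unless $M$ is one of four manifolds. In census notation they are $m004$ (the figure-eight knot exterior), its sister $m003$, and $m006$ and $m009$. They have pairs of exceptional slopes with intersection numbers $8$, $8$, $7$ and $6$ respectively. We prove the conjecture for intersection numbers $7$ and $8$.

\begin{theorem}\label{thm:main}
If $M$ is not $m003$, $m004$ or $m006$, then any two exceptional slopes on $\partial M$ have intersection number at most $6$.
\end{theorem}

None of the three exceptions can be omitted, and $m009$ shows that $6$ is attained. The theorem falls short of Gordon's conjecture in one respect: we do not prove that intersection number $6$ occurs only for his four manifolds. Theorem \ref{thm:six} restricts any further example.

A set of slopes with pairwise intersection numbers at most $6$ has at most $8$ elements \cite[Lemma 8.2]{Ago1}, and $m003$ and $m006$ have $8$ and $7$ exceptional slopes \cite{MP}. So Theorem \ref{thm:main} also implies the theorem of Gabai, Haraway, Meyerhoff, Thurston and Yarmola \cite{GHMTY} that only the figure-eight knot exterior has more than $8$ exceptional slopes. It does not use their computer search.

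The nine manifolds in Figure \ref{fig:list} come from the Mom technology of Gabai, Meyerhoff and Milley \cite{GMM1,GMM2}.

\begin{figure}[htp]
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$m412$ & $s596$ & $s647$ & $s774$ & $s776$ & $s780$ & $s785$ & $s898$ & $s959$\\
\hline
\end{tabular}
\end{center}
\caption{}\label{fig:list}
\end{figure}

We call $M$ {\sl listed} if it is a Dehn filling of one of these, or if it has an ideal triangulation with at most six tetrahedra. Gordon's conjecture is known for listed manifolds. For all others we prove the following result, in which length and area are measured on the boundary of the maximal cusp, called the {\sl cusp torus}.

\begin{theorem}\label{thm:normalised}
Suppose that $M$ is not listed, and let $A$ be the area of its cusp torus. Then every exceptional slope has length less than $\sqrt{7A}$.
\end{theorem}

The proof compares two estimates, both expressed in terms of the second shortest arc from the cusp to itself. The first is an upper bound on length. It uses the fact that a straight line of slope $s$ meets the centres of only two shortest-class horoballs per period, so that the boundary of an efficient pleated surface has to zigzag. The second is a lower bound on area, obtained from the faces of the Ford domain. Some of the results that we quote were proved by computer, but the new arguments need only a calculator.

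Section 2 reviews earlier work. Section 3 fixes notation and shows that the canonical decomposition of an unlisted manifold has few triangles on any two or three edges. Section 4 contains the length estimate. Section 5 develops the tools for the area estimate, which is proved in Section 6. The two estimates are combined in Section 7.

\section{Historical survey}

Gordon's conjecture has been approached both topologically and geometrically. The topological approach studies how essential surfaces in two fillings intersect. In this way Gordon \cite{Gor2} found all pairs of toroidal fillings with intersection number at least $6$, and this is the origin of his four examples. Small Seifert fibre spaces are the main obstacle, because their essential tori are only immersed. See the work of Boyer, Gordon and Zhang \cite{BGZ} for progress when the other filling is toroidal.

The geometric approach rests on the inequality
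\begin{equation}\label{eq:basic}
\Delta(s_1,s_2)\le \ell_1\ell_2/A,
\end{equation}
where $\ell_i$ is the length of $s_i$. The $6$-theorem of Agol \cite{Ago1} and Lackenby \cite{Lac}, together with Perelman's geometrisation theorem \cite{MT}, gives $\ell_i\le 6$ for exceptional slopes. Lower bounds for $A$ were found by Adams \cite{Ada}, by Cao and Meyerhoff \cite{CM}, and by Gabai, Meyerhoff and Milley \cite{GMM2}. Lackenby and Meyerhoff \cite{LM} made the $6$-theorem depend on the second shortest arc, and combined it with Mom technology and a computer search to obtain $\Delta\le 8$. Their paper is the closest to this one, and we follow its overall strategy.

Agol \cite{Ago2} proved that only finitely many manifolds have $\Delta>5$, without identifying them. Martelli and Petronio \cite{MP} classified the exceptional fillings of $s776$, and Dunfield \cite{Dun} verified Gordon's conjecture for manifolds with at most nine ideal tetrahedra. By a large rigorous computation, Gabai, Haraway, Meyerhoff, Thurston and Yarmola \cite{GHMTY} showed that if $A\le 5.24$ then $M$ is a filling of one of sixteen manifolds. They, and Crawford \cite{Cra}, used this to bound the number of exceptional slopes. Since $\Delta\ge7$ forces $A\le 36/7$, a further computer analysis of those sixteen families should give another route to Theorem \ref{thm:main}. We have not found such an analysis in the literature.

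\section{Horoballs and Mom structures}

Let $\Gamma=\pi_1(M)$ act on $\mathbb H^3$. The maximal cusp lifts to a family of horoballs, whose centres we call {\sl cusp points}. If the horoballs at $p$ and $q$ are a distance $d$ apart, put $\lambda(p,q)=\exp(d/2)$. The group $\Gamma$ acts freely on unordered pairs of cusp points. We call its orbits {\sl classes}, and number them so that the corresponding values of $\lambda$ satisfy $1=e_1\le e_2\le\cdots$. The {\sl weight} of class $n$ is $x_n=e_n^{-2}$. We set
$$x=\max\{x_2,1/2\}.$$

In the upper half-space model, take the horoball at $\infty$ to be $\{z\ge1\}$. Its stabiliser $\Gamma_\infty$ is a lattice of co-area $A$. For each class, the points $p$ with $\{\infty,p\}$ in that class form two $\Gamma_\infty$-orbits, one for each end of the corresponding geodesic in $M$. By \cite[Lemma 3.2]{LM},
\begin{equation}\label{eq:dist}
|p-q|=\frac{\lambda(p,q)}{\lambda(\infty,p)\,\lambda(\infty,q)}.
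\end{equation}
A triple of cusp points has {\sl type} $(a,b,c)$, and {\sl involves} $a$, $b$ and $c$, if its three pairs lie in these classes. It is {\sl scalene} if the classes are distinct. We quote three results.

\begin{theorem}[{\cite[Theorem 8.1]{LM}, \cite[Section 3.2]{Dun}}]\label{thm:listed}
If $M$ is listed and is not $m003$, $m004$, $m006$ or $m009$, then any two exceptional slopes have intersection number at most $5$.
\end{theorem}

\begin{theorem}[{\cite{GMM2}; see \cite[Lemma 3.1 and Theorem 3.3]{LM}}]\label{thm:triples}
There is no triple of type $(n,n,n)$. If there are two $\Gamma$-inequivalent triples of type $(1,1,n)$ with $e_n<1.5152$, then $M$ is listed.
\end{theorem}

Suppose that $N\subset M$ is built from a collar $\partial M\times[0,1]$ by attaching 1-handles and 2-handles to $\partial M\times1$. The components of $\partial M\times 1$ minus the handles are called {\sl lakes}.

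\begin{theorem}[{\cite[Section 1 and Theorems 4.1 and 5.1]{GMM1}; see \cite[Section 3]{LM}}]\label{thm:mom}
Suppose that $N$ has $k\le3$ handles of each index, that each 2-handle runs over 1-handles exactly three times, and that each 1-handle is run over at least twice. Suppose also that $\partial N$ is a union of tori, that every lake is a disc, and that $\pi_1(N)$ has non-abelian image in $\Gamma$. Then $M$ is a Dehn filling of a manifold in Figure \ref{fig:list}.
\end{theorem}

Take the 2-skeleton of the Epstein--Penner decomposition of $M$ \cite{EP}, and cut each polygon into ideal triangles along diagonals. Call the resulting embedded complex $K$. We identify each edge of $K$ with its class. The next result is a variant of the analysis in \cite[Sections 7 and 8]{GMM2}. We give a proof because we need it for arbitrary classes, and because we need the exact form of the exception.

\begin{proposition}\label{pro:sparse}
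Suppose that $M$ is not listed.
\begin{enumerate}
\item Two distinct triangles of $K$ together involve at least three classes.
\item Suppose that three distinct triangles of $K$ together involve only three classes. Then exactly one of them is not scalene, and it determines the other two.
\end{enumerate}
In particular, any three classes support at most three triangles.
\end{proposition}

\begin{proof}
Let $Y$ be a union of $k\le 3$ triangles with at most $k$ edges, and minimal with this property. By Theorem \ref{thm:triples}, $k\ge2$. By minimality, $Y$ has exactly $k$ edges, each of valence at least two. We must show that $k=3$ and that $Y$ is as in (2).

Let $N$ be a regular neighbourhood of the union of $Y$ and the cusp, with its natural handle structure. Then $\chi(\partial N)=0$. The link of $Y$ in the cusp torus is a graph $G$ with $2k$ vertices and $3k$ straight edges. The surface $\partial N-\partial M$ consists of lakes and $2k$ {\sl faces}, which are the sides of the triangles. Call a component of the union of the faces a {\sl sheet}. Each sheet has an even number of faces. Its boundary curves follow paths in $G$ that do not backtrack, so a null-homotopic one has at least three edges.

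\smallskip\noindent{\sl Case 1: some sheet is planar and has only null-homotopic boundary curves.}
This sheet lifts to $\mathbb H^3$, and gives a triangulated sphere with no loops and with all degrees at least three. So it is a tetrahedron or a triangular bipyramid. Its vertices are distinct cusp points, since if the poles of the bipyramid coincided then an edge would have valence one.

Suppose that the sheet contains all $2k$ faces. Cap off its lift with discs in the horospheres. The resulting sphere bounds a ball outside the horoballs, so the lakes lie either inside all of its boundary curves or outside all of them. But a neighbourhood of $G$ has Euler characteristic $-k$ and $k+2$ boundary curves, so it has a planar component, which lies in a disc. The outermost boundary curve of this component has its lake outside. As the component contains a cycle, another boundary curve has its lake inside. This is a contradiction.

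So $k=3$ and the sheet is a tetrahedron. Two of its faces, $pqr$ and $pqt$, come from the same triangle, so some $g\in\Gamma$ takes the first to the second. It cannot preserve $\{p,q\}$, so we may assume that $g\{r,p\}=\{p,q\}$ and $g(q)=t$. If $g(p)=p$, then with $p=\infty$ the points $r,q,t$ are equally spaced on a line, and the edges $pq$ and $rt$ cross. Hence $g(r)=p$ and $g(p)=q$, and the vertices are $p_i=g^i(r)$ for $0\le i\le 3$.

The triangle $p_0p_1p_2$ is not scalene, and both of its sides have been used. So $p_0p_1p_3$ and $p_0p_2p_3$ come from other triangles, and they are scalene by minimality. They are inequivalent, because we have just seen that equivalent faces are not scalene. Finally, $g$ and $g^{-1}$ are the only elements taking one edge of $p_0p_1p_2$ to another, so this triangle determines the other two.

\smallskip\noindent{\sl Case 2: there is no such sheet.}
Then $\partial N$ contains no sphere, and so it is a union of tori. By Theorem \ref{thm:mom}, some lake is not a disc. Let $\gamma$ be a simple closed curve that is essential in this lake, and let $S$ be the torus of $\partial N$ containing it.

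Suppose that $\gamma$ is null-homotopic in the cusp torus. Then either $\gamma$ bounds a disc in $S$ that contains a sheet, or $S$ compresses along $\gamma$ to a sphere. Both alternatives put us in Case 1. So $\gamma$ represents a primitive parabolic element. Now $S$ does not lie in a ball, and it is not boundary parallel, because $N$ contains an essential arc. Hence $S$ bounds a solid torus $V$ outside $N$, and $\gamma$ is a longitude of $V$.

Suppose that $S=\partial N-\partial M$. The union of $V$ and the part of the collar over an annular neighbourhood of $\gamma$ is a solid torus meeting $\partial M$ in a longitudinal annulus. Removing it leaves a copy of $M$, which has a spine made of $Y$ and an annulus containing $G$. Resolving each edge of valence $v$ into $v-2$ triple edges gives an almost simple spine with $2\sum(v-2)=2k\le6$ true vertices. By \cite[Theorem 2.2.4]{Mat}, $M$ then has a special spine with at most six vertices. The dual triangulation shows that $M$ is listed, contrary to hypothesis.

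So $S$ has at most $2k-2$ faces. Consider a sheet in $S$, with $f$ faces. It lies in the annulus $S-\gamma$, so it has two boundary curves parallel to $\gamma$ and $f/2$ null-homotopic ones. Lift it to a $\gamma$-invariant strip in $\mathbb H^3$, with $\gamma(\infty)=\infty$. The faces along the two essential curves form two vertical walls over polygonal lines. If $f=2$, both walls stand on the same orbit of vertices and coincide, so an edge has valence one. Hence $f=4$, $k=3$, and the two lines are separated by the lift of an annular lake. Each line therefore uses just one of the two orbits of vertices, say those of $p$ and $q$. Two faces of $S$ are $(\infty,p,\gamma p)$ and $(\infty,q,\gamma q)$, and the other two have all their vertices in these orbits.

The remaining torus of $\partial N-\partial M$ has two faces. By what we have just shown, its lakes are discs, so these faces form a once-punctured torus and have the same type. They come from different triangles, as otherwise that triangle would share no edge with the rest of $Y$. By minimality both are scalene. So the two walls are the two sides of the third triangle, and $\{\infty,p\}$ and $\{\infty,q\}$ lie in the same class $n$. A scalene face of $S$ has an edge in class $n$, and together with $\infty$ this edge forms a triple of type $(n,n,n)$. This contradiction rules out Case 2.
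\end{proof}

\section{A further improvement to the 6-theorem}

Put $e=x^{-1/2}=\min\{e_2,\sqrt2\}$, and define
$$\delta=e+\frac2e-2-x=(e-1)\Bigl(1-\frac1e+\frac1{e^2}\Bigr),\qquad \rho=\min\{\delta,0.185\},$$
$$R(x)=4+2x+\tfrac43(\delta-\rho).$$
Note that $0\le\rho\le\delta\le e-1$. As a function of $x\in[1/2,1]$, $\delta$ is convex and decreasing. So $R$ is convex.

\begin{theorem}\label{thm:length}
Suppose that $M$ is not listed, and that $5.19\le L\le\sqrt{7A}$. If some exceptional slope has length at least $L$, then $L\le R(x)$.
\end{theorem}

We start with a surface of the kind used in \cite{Ago1,Lac}.

\begin{lemma}\label{lem:surface}
Let $s$ be exceptional. Then there are a compact connected orientable surface $F$ and a map $(F,\partial F)\to(M,\partial M)$ with the following properties.
\begin{enumerate}
\item Every boundary curve has essential image in $\partial M$, and no essential embedded arc has image homotopic into $\partial M$ relative to its endpoints.
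\item There are $n$ boundary curves, called {\sl ordinary}, that map to multiples of $s$, where $0<-\chi(F)\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M(s)=M\cup V$. Consider maps $\Sigma\to M(s)$ of three kinds:
\begin{enumerate}
\item[(a)] a disc that is non-trivial in $\pi_2(M(s),V)$;
\item[(b)] an annulus whose boundary curves are essential in $V$, and whose spanning arc is not homotopic into $V$ relative to its endpoints;
\item[(c)] a $\pi_1$-injective torus.
\end{enumerate}
If $\pi_2(M(s))\ne0$ or $\pi_1(M(s))$ is finite, there is a map of kind (a). Otherwise geometrisation provides one of kind (c). By transversality we may assume that $n$ disjoint discs in the interior of $\Sigma$ map into $V$, and that their complement $F$ maps into $M$, with $\partial F$ mapping into $\partial M$. Minimise $n$ over maps of kind (a) if there are any, and otherwise over maps of kinds (b) and (c).

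If the boundary of one of the $n$ discs were inessential in $\partial M$, we could push that disc into $\partial M$ and reduce $n$. If $\partial\Sigma$ were inessential in $\partial M$, we would be in case (a). Capping it off would give an essential sphere, so $n\ge1$, and deleting one of the $n$ discs would give a smaller map of kind (a).

Suppose that an essential embedded arc can be homotoped into $\partial M$, and perform this homotopy on a neighbourhood of the arc. The arc does not join two different components of $\partial\Sigma$. If it joins different components of $\partial F$, merging them reduces $n$. If its ends lie on the same component, there are two possibilities. It may cut off a subdisc of $\Sigma$ containing some of the $n$ discs, and in case (a) not all of them. This subdisc is trivial in $\pi_2(M(s),V)$, and pushing it into $V$ reduces $n$. Or it may run around the annulus or torus $\Sigma$. Cutting along it then leaves one or two annuli with fewer than $n$ discs, and one of these is of kind (b). This proves (1).

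By (1) and the hyperbolicity of $M$, $F$ is not a disc, an annulus or a torus. So $0<-\chi(F)=n-\chi(\Sigma)\le n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Let $s$ be exceptional, with length $\ell\ge L$. By the $6$-theorem, $L\le6$. Take $F$ from Lemma \ref{lem:surface}, and regard its boundary curves as punctures. Each essential embedded arc in $F$ determines a class. Choose a maximal family $\mathcal G$ of disjoint non-parallel arcs of class $1$, and extend it to an ideal triangulation. This has $N=-2\chi(F)\le2n$ triangles.

Straightening the triangles makes $F$ a pleated surface with a complete hyperbolic metric. The cusp of $M$ determines a horocycle at each puncture $v$. Its length $\ell_v$ is that of a closed polygonal path in the cusp torus, whose vertices correspond to the ends of edges at $v$. Let $j_v$ be the number of ends of $\mathcal G$ at $v$, call the corresponding vertices {\sl marked}, and put $J=\sum j_v$.

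\smallskip\noindent{\sl Claim 1.} $\sum\ell_v\le N(2+x-\delta)+\delta J$ and $J\le 5N/3$.
\smallskip

We use Penner's $\lambda$-lengths on $F$ \cite{Pen}, that is, $\exp(d/2)$ where $d$ is the signed length of a geodesic arc between the horocycles. (For a related use of horoball packings of surfaces, see \cite{HP}.) The pleating map is $1$-Lipschitz, so an embedded arc of class $m$ has $\lambda$-length at least $e_m$. A triangle with $\lambda$-lengths $a,b,c$ contributes
$$f(a,b,c)=\frac{a^2+b^2+c^2}{abc}=\frac{2C_a}a+\frac{2C_b}b+\frac{2C_c}c,\qquad C_a=\frac{b^2+c^2-a^2}{2bc},$$
to $\sum\ell_v$, whichever ideal triangulation of $F$ we use.

An edge is {\sl Delaunay} if its two values of $C$ have non-negative sum. Repeatedly flipping non-Delaunay edges produces a triangulation in which every edge is Delaunay \cite[Theorem 4.8]{Spr}. The arcs of $\mathcal G$ have the least possible $\lambda$-length, so they are never flipped. By the maximality of $\mathcal G$, every other edge of the final triangulation has $\lambda$-length at least $e$. Moreover each triangle satisfies the triangle inequalities. For if some $C$ were less than $-1$, the adjacent triangle would have a longer edge with $C<-1$, and this cannot continue for ever. So $C_a,C_b,C_c$ are the cosines of three angles with sum $\pi$, and hence
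$$2YZC_a+2ZXC_b+2XYC_c\le X^2+Y^2+Z^2\quad\text{for all real }X,Y,Z.$$

Put $a'=1$ for edges in $\mathcal G$ and $a'=e$ for the others. By the Delaunay condition, replacing each term $2C_a/a$ by $2C_a/a'$ does not decrease the total. The last inequality, with $X^2=a'/(b'c')$ and so on, then gives $\sum\ell_v\le\sum f(a',b',c')$. No triangle has three sides in $\mathcal G$, and
$$f(1,1,e)=2+x+\delta,\qquad f(1,e,e)=2+x,\qquad f(e,e,e)\le 2+x-\delta.$$
The last of these is equivalent to $(e-1)^2(e-2)\le0$. This proves the first inequality of the claim.

Suppose that two triangles, each with two sides in $\mathcal G$, share their third side. By Lemma \ref{lem:surface}, the resulting quadrilateral gives four distinct cusp points. By \eqref{eq:dist} and the triangle inequality, the values of $\lambda$ on its diagonals have product at most $2$. So one diagonal lies in a class $m$ with $e_m\le\sqrt2$. The two triples of type $(1,1,m)$ that contain it are inequivalent, because $\Gamma$ acts freely on pairs. This contradicts Theorem \ref{thm:triples}. So if $N_i$ triangles have $i$ sides in $\mathcal G$, then $N_2\le 2N_1+3N_0$. Hence $5N-3J=5N_0+2N_1-N_2\ge0$.

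\smallskip\noindent{\sl Claim 2.} Every puncture has $\ell_v\ge ej_v$. An ordinary puncture has $\ell_v\ge L+\rho(j_v-2)$.
\smallskip

Lift the polygonal path to the plane, and call the part between consecutive marked points a {\sl step}. The endpoints of a step are distinct. Indeed, if they come from the same arc of $\mathcal G$, then they lie in different $\Gamma_\infty$-orbits or differ by a non-zero translation. If they come from different arcs, apply Lemma \ref{lem:surface} to the embedded arc that runs along one and back along the other. By \eqref{eq:dist} and Theorem \ref{thm:triples}, each step therefore has length at least $e$.

Now let $v$ be ordinary, and write $j=j_v$. The inequality is clear for $j\le2$. For $j\ge6$ we have $\ell_v\ge ej\ge 6+\rho j$. If $v$ maps to a proper multiple of $s$, then $\ell_v\ge\max\{2L,j\}\ge L+j/2$. So assume that $3\le j\le5$ and that the path has period $s$.

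Measure {\sl height} perpendicular to $s$. Heights within a $\Gamma_\infty$-orbit differ by multiples of $w=A/\ell\ge L^2/(7\ell)$, and the marked points lie in only two orbits. Suppose that two of the $j$ marked points have the same orbit and height. They cut a period into two parts, one of length at least $\ell$ and the other of length at least $1$. So $\ell_v\ge L+1$, which suffices. Otherwise, one of the following holds.
\begin{enumerate}
\item[(i)] $j=3$. Two heights differ by at least $w$, so $\ell_v^2\ge\ell^2+4w^2$.
\item[(ii)] Three marked points lie in one orbit. Then $\ell_v^2\ge\ell^2+16w^2$.
\item[(iii)] $j=4$, with two points in each orbit. Then $(\ell_v-2e)^2\ge(\ell-2e)^2+4w^2$.
\end{enumerate}
To see (iii), choose two disjoint steps, each joining one of the two lowest marked points to one of the two highest. Their changes in height total at least $2w$, and their total length $\tau$ is at most $\ell_v-2e$. So $\ell\le\ell_v-\tau+\sqrt{\tau^2-4w^2}$, and the right-hand side increases with $\tau$.

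With $w=L^2/(7\ell)$, all three lower bounds increase with $\ell$ for $\ell\ge L$. So we may put $\ell=L$ and $w=L/7$. Then (i) gives $\ell_v\ge1.04L\ge L+\rho$, and (ii) gives $\ell_v\ge1.15L\ge L+3\rho$. In (iii) we get $\ell_v\ge L+2\rho$ provided that
$$\rho(L-2e+\rho)\le L^2/49.$$
It is enough to check this at $L=5.19$, where the right-hand side exceeds $0.549$. If $e\ge1.21$, the left-hand side is at most $0.185\times2.955<0.547$. If $e\le1.21$, then $\rho\le0.18$ and $e\ge1+\rho$, so it is at most $\rho(3.19-\rho)<0.542$. This proves the claim.

\smallskip
By Claim 2, $\sum\ell_v\ge n(L-2\rho)+\rho J$. Claim 1 now gives
$$n(L-2\rho)\le N(2+x-\delta)+(\delta-\rho)J\le 2n\bigl(2+x-\delta+\tfrac53(\delta-\rho)\bigr),$$
which rearranges to $L\le R(x)$.
\end{proof}

\section{Area control from the Ford domain}

As in \cite{CM,GMM2,LM}, we place discs in the cusp torus and subtract their overlaps. Our discs are horizontal slices of the hemispheres that bound the Ford domain. The advantage is that only the triangles of $K$ contribute overlaps. This principle is familiar from Edelsbrunner's work on unions of balls \cite{Ede}.

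For a cusp point $p\ne\infty$, write $x_p=\lambda(\infty,p)^{-2}$. The Ford domain lies above the hemispheres with centres $p$ and radii $\sqrt{x_p}$. Its faces project to the sets
$$F_p=\{z: x_p-|z-p|^2\ge x_q-|z-q|^2\text{ for all }q\},$$
which tile the plane, and it is dual to the Epstein--Penner decomposition. If $x_p>1/2$, then $|p-q|^2\ge x_px_q>x_q-x_p$ for all $q\ne p$, so $p$ is an interior point of $F_p$. Thus {\sl every class of weight greater than $1/2$ is an edge of $K$.}

Suppose that $(\infty,p)$ covers an edge of $K$. Then, up to a null set, $F_p$ is cut out by just those $q$ for which $(\infty,p,q)$ covers a triangle of $K$. For an edge of the decomposition this is duality. For an added diagonal, the two triangles give opposite half-planes.

Let $t$ be a triangle of $K$. The two corresponding hemispheres cross, so by \eqref{eq:dist} the values $\lambda_1,\lambda_2,\lambda_3$ on its edges are the side lengths of a Euclidean triangle. Let its angles be $\theta_i$, and let its circumcircle have diameter $u^{-1/2}$. We call $t$ {\sl obtuse} if this Euclidean triangle is. If $(\infty,p)$ is the $i$th edge of a lift of $t$, then \eqref{eq:dist} shows that the corresponding side of $F_p$ has signed distance
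$$d_i=\cos\theta_i/\lambda_i=\sqrt u\cot\theta_i$$
from $p$. Hence $d_i^2=\lambda_i^{-2}-u$ and $d_1d_2+d_2d_3+d_3d_1=u$.

Fix $y\ge0$. Take a disc whose squared radius is $\max\{0,\lambda_i^{-2}-y\}$, and let $S_i$ be the area of the part beyond a line at signed distance $d_i$ from its centre. Define
$$o_t(y)=2(S_1+S_2+S_3),\qquad w_n(y)=2\pi\max\{0,x_n-y\}.$$
Each edge of $K$ gives two sets $F_p$ modulo $\Gamma_\infty$, and each of these contains the disc about $p$ apart from the pieces just measured. This proves the following.

\begin{lemma}\label{lem:area}
For every $y\ge0$ we have $A\ge\sum_n w_n(y)-\sum_t o_t(y)$, where the sums are over the edges and the triangles of $K$.
\end{lemma}

Define the {\sl level} of $t$ to be $\eta=D^{-2}$, where $D$ is the diameter of the smallest disc containing the Euclidean triangle. If $t$ is obtuse, $\eta$ is the least weight of its edges. Otherwise $\eta=u$. In either case $\eta$ is at most the weight of each edge.

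\begin{lemma}\label{lem:plane}
Suppose that $\alpha_1,\alpha_2,\alpha_3\ge0$ and $\alpha_1+\alpha_2+\alpha_3+2\sqrt{\alpha_1\alpha_2\alpha_3}\ge1$. Then $\eta\le\sum\alpha_i\lambda_i^{-2}$.
\end{lemma}

\begin{proof}
Let $\{i,j,k\}=\{1,2,3\}$ throughout. The symmetric matrix with zero diagonal and $jk$-entry $\sqrt{\alpha_i}$ has characteristic polynomial $X^3-X\sum\alpha_i-2\sqrt{\alpha_1\alpha_2\alpha_3}$. So its largest eigenvalue is at least $1$. Hence there are $m_i\ge0$ with $\sum m_i=1$ and $2\sum_i\sqrt{\alpha_im_jm_k}\ge1$. Masses $m_i$ at the vertices of the Euclidean triangle have variance $\sum_i m_jm_k\lambda_i^2$, which is at most $D^2/4$. The Cauchy--Schwarz inequality now gives $1\le D^2\sum\alpha_i\lambda_i^{-2}$.
\end{proof}

Taking $\alpha_3=1/(4v^2)$ and $\alpha_1=\alpha_2=(1-\sqrt{\alpha_3})/2$, we obtain
\begin{equation}\label{eq:ear}
\eta\le 1-\frac1{4v}\quad\text{if $v\ge\tfrac12$ and some edge of $t$ has weight at most $v$.}
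\end{equation}
From now on, $\kappa=4.02$.

\begin{lemma}\label{lem:overlap}
Let $t$ be a triangle of $K$ with level $\eta$.
\begin{enumerate}
\item $o_t(y)=0$ for $y\ge\eta$, and $o_t(y)\le o_t(y')+2\pi(y'-y)$ for $y\le y'$. In particular, $o_t\le w_n$ for every class $n$ involved in $t$.
\item If $t$ is not obtuse and $4/9\le y\le\eta$, then $o_t(y)\le\kappa(\eta-y)$.
\item $o_t(4/9)\le\kappa\bigl(5/9-1/(4x)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $y\ge u$, then $S_i$ is zero unless $\theta_i$ is obtuse, in which case it is the area of the whole disc. If $y<u$, put $\varepsilon=\sqrt{u-y}$ and $z_i=d_i/\varepsilon$. Then
$$S_i=\varepsilon^2\phi(z_i),\qquad\phi(z)=(1+z^2)\arccot z-z,\qquad -\frac{dS_i}{dy}=\arccot z_i\in(0,\pi).$$
Two of the $z_i$ are positive, and $z_1z_2+z_2z_3+z_3z_1=u/\varepsilon^2\ge1$. The addition formula for the cotangent gives $\sum\arccot z_i\le\pi$, and (1) follows.

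(2) Order the edges so that $z_1\ge z_2\ge z_3\ge0$. We have $\varepsilon^2(1+z_1^2)\le1-y\le5y/4$, so
$$z_1(z_2+2z_3)\ge z_1z_2+z_2z_3+z_3z_1=1+y/\varepsilon^2\ge(9+4z_1^2)/5.$$
Since $9/z_1+4z_1\ge12$ and $9/z_1+4z_1\ge6+3z_2$, it follows that
$$z_2+2z_3\ge12/5,\qquad z_2+5z_3\ge3.$$
On $[0,\infty)$ the function $\phi$ is convex and decreasing. So $\sum\phi(z_i)\le2\phi(z_2)+\phi(z_3)$, and it suffices to evaluate this at the corners $(z_2,z_3)=(4/5,4/5)$, $(2,1/5)$ and $(3,0)$ of the permitted region. The values are less than $2.009$, $1.865$ and $2.006$, and so less than $\kappa/2$.

(3) Every triangle has an edge of weight at most $x$, so the non-obtuse case follows from (2) and \eqref{eq:ear}. Let $t$ be obtuse, with least weight $v>4/9$. Each other weight $v'$ satisfies $1/v>1+1/v'$, and hence
\begin{equation}\label{eq:obtuse}
v<1/2,\qquad v'>4v-1.
\end{equation}
If $t$ is not of type $(1,1,n)$, then $x>7/9$, and the bound $o_t(4/9)\le\pi/9$ from (1) suffices. Otherwise, compare $t$ with the right-angled triangle with sides $1,1,\sqrt2$, for which the proof of (2) gives $o(4/9)\le\kappa/18$. The two unit sides of $t$ have larger $d_i$, and hence smaller $S_i$. The long side has $d_3=-(1/2-v)/\sqrt v$, and its disc has radius $r=\sqrt{v-4/9}<1/4$. So $S_3\le\pi r^2/2+2r|d_3|\le\pi/36$, which is its value for the right-angled triangle.
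\end{proof}

We will use six affine functions $\Pi_i(a,b)=\alpha_1+\alpha_2a+\alpha_3b$, with these coefficients.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
 & $\Pi_0$ & $\Pi_1$ & $\Pi_2$ & $\Pi_3$ & $\Pi_4$ & $\Pi_5$\\
\hline
$\alpha_1$ & 0.130 & 0.089 & 0.108 & 0.058 & 0.132 & 0.059\\
$\alpha_2$ & 0.129 & 0.260 & 0.200 & 0.289 & 0.180 & 0.160\\
$\alpha_3$ & 0.550 & 0.449 & 0.488 & 0.476 & 0.476 & 0.628\\
\hline
\end{tabular}
\end{center}

\noindent Each satisfies the hypothesis of Lemma \ref{lem:plane}, and also $\Pi_i(7/9,4/9)\ge4/9$ and $\Pi_i(1,1/2)\ge0.532$. We write $E(b)=\Pi_0(1,b)=0.259+0.55b$.

\begin{lemma}\label{lem:linear}
Suppose that the edges of $t$ have weights at most $1$, $a$ and $b$, where $1\ge a\ge b$. Then $\eta\le\Pi_i(a,b)$, and $o_t(y)\le\kappa(\Pi_i(a,b)-y)$ whenever $4/9\le y\le\Pi_i(a,b)$.
\end{lemma}

\begin{proof}
By the previous two lemmas, we need only consider an obtuse triangle with least weight $v>y$. By \eqref{eq:obtuse},
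$$\Pi_i(a,b)\ge\Pi_i(4v-1,v)\ge\frac49+\frac{2\pi}\kappa\Bigl(v-\frac49\Bigr).$$
The second inequality is affine in $v$, and holds at $v=4/9$ and $v=1/2$. So $\kappa(\Pi_i(a,b)-y)\ge2\pi(v-y)\ge o_t(y)$.
\end{proof}

\section{The case analysis}

\begin{theorem}\label{thm:area}
If $M$ is not listed, then
$$A\ge3.19+1.34x\qquad\text{and}\qquad A\ge1.944+3.206x.$$
\end{theorem}

\begin{proof}
In each case we choose $y$ and apply Lemma \ref{lem:area}. Only triangles with level greater than $y$ contribute, and we call these {\sl active}. By Lemma \ref{lem:overlap}(1), a class can {\sl pay for} any one triangle that involves it, in the sense that both terms may be dropped.

Call a triangle {\sl simple} if it involves class $1$ and exactly one other class. Proposition \ref{pro:sparse} has two immediate consequences.
\begin{enumerate}
\item[(S1)] Each class other than $1$ lies in at most one simple triangle.
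\item[(S2)] If there is a scalene triangle of type $(1,b,c)$, then $b$ and $c$ do not both lie in simple triangles.
\end{enumerate}
If every triangle is simple, then $y=0$ gives $A\ge2\pi$. So let $t_1$ be a non-simple triangle of greatest level, and call this level $y_1$.

Suppose first that $x_2\le1/2$. We must show that $A\ge3.86$. Take $y=y_1$. If $t_1$ does not involve class $1$, then Lemma \ref{lem:plane} with all $\alpha_i=1/4$ gives $y\le3/8$, so $A\ge w_1>3.92$. Otherwise $t_1$ has type $(1,b,c)$, where $b$ lies in no simple triangle. The coefficients $(0.053,0.277,0.5)$ give $y\le0.1915+x_b/2$. So $A\ge2\pi(1+x_b-2y)>3.87$.

From now on $x=x_2>1/2$, so class $2$ is an edge of $K$. We define {\sl stopping} triangles in one of two ways.
\begin{itemize}
\item Suppose that class $2$ lies in a simple triangle $T$. A triangle is stopping if it involves two distinct classes other than $1$ and $2$. By Proposition \ref{pro:sparse}, each class other than $1$ and $2$ lies in at most one non-stopping triangle, with at most one exception. The exceptional class $r$, if it exists, lies in exactly two, both of type $(1,2,r)$.
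\item Suppose that there is no such $T$. Let $h$ be an edge of $K$ of greatest weight, other than $1$ and $2$. A triangle is stopping if it is not simple and involves a class other than $1$, $2$ and $h$.
\end{itemize}
Let $t_0$ be a stopping triangle of greatest level, and call this level $y_0$. If there is none, put $y_0=0$.

In Cases 1--3 we assume that $y_0>4/9$, and take $y=y_0$. We keep four classes $1,2,b,c$, and at most four active triangles are left unpaid. We bound each of their overlaps by $\kappa(B_i-y)$, using Lemma \ref{lem:linear}, or Lemma \ref{lem:overlap}(2) and \eqref{eq:ear} in the case of $T$. Each $B_i$ below is also an upper bound for the level of $t_0$, so these estimates remain valid for triangles that are absent or inactive. Thus
\begin{equation}\label{eq:four}
A\ge2\pi(1+x+x_b+x_c)-(8\pi-4\kappa)y-\kappa\sum B_i.
\end{equation}

\smallskip\noindent{\sl Case 1: $T$ exists and $t_0$ has type $(1,b,c)$.}
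If $r$ is one of $b$ and $c$, let it be $b$. Otherwise, use (S2) to arrange that $b$ lies in no simple triangle, and then replace $b$ by $r$ if $r$ exists and $x_r\ge x_b$. The unpaid triangles are $T$, at most one involving $c$, and at most two with weights at most $1,x,x_b$. So we may take
$$\sum B_i=1-\frac1{4x}+E(x_c)+2\Pi_2(x,x_b),\qquad y\le\Pi_1(x_b,x_c).$$
After substitution in \eqref{eq:four}, the coefficients of $x_b$ and $x_c$ are positive. Dropping these terms leaves
\begin{equation}\label{eq:c1}
A\ge1.005/x+4.675x-0.453.
\end{equation}

\smallskip\noindent{\sl Case 2: $T$ exists and $t_0$ does not involve class $1$.}
Let $b$ and $c$ be the two edges of $K$ of greatest weight other than $1$ and $2$, with $x_b\ge x_c$. The unpaid triangles are $T$, at most one for each of $b$ and $c$, and possibly a second triangle of type $(1,2,r)$. So
$$\sum B_i=1-\frac1{4x}+E(x_b)+E(x_c)+\Pi_2(x,x_b),\qquad y\le0.089x+0.26x_b+0.449x_c.$$
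In \eqref{eq:four}, $x_c$ now has positive coefficient and $x_b$ has negative coefficient. Using $x_b\le x$, we get
\begin{equation}\label{eq:c2}
A\ge1.005/x+4.43x-0.254.
\end{equation}

\smallskip\noindent{\sl Case 3: $T$ does not exist.}
Let $b=h$, and let $c\ne1,2,h$ be a class involved in $t_0$. Then $t_0$ has weights at most $1,x,x_c$. The classes $1,2,b$ support at most three triangles. At most one of these has type $(1,1,b)$, and the others have weights at most $1,x,x_b$. The only other unpaid triangle is a possible simple one involving $c$. So, for $i=3$ or $4$,
$$\sum B_j=E(x_b)+E(x_c)+2\Pi_i(x,x_b),\qquad y\le\Pi_i(x,x_c).$$
The terms of \eqref{eq:four} in $x_b$ and $x_c$ total at least $0.245x_b-0.237x_c\ge0$. We obtain $A\ge3.209+1.343x$ from $i=3$, and $A\ge1.944+3.206x$ from $i=4$, as required.

\smallskip
In the remaining cases $y_0\le4/9$. Define
$$\sigma(v)=2\pi\Bigl(v-\frac49\Bigr)-\kappa\Bigl(\frac59-\frac1{4v}\Bigr).$$

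\smallskip\noindent{\sl Case 4: $y_1>4/9$.}
Take $y=4/9$. Choose $b$ so that $1,2,b$ support an active non-simple triangle, taking $b=r$ if the triangles of type $(1,2,r)$ are active. The other classes pay for all active triangles not supported by $1,2,b$. By Proposition \ref{pro:sparse}, at most three triangles remain, and all but at most one have weights at most $1,x,x_b$. Apply Lemma \ref{lem:overlap}(3) to that one, and Lemma \ref{lem:linear} to the others. Since $\Pi_5(x,x_b)>4/9$ and $2\kappa<10$,
\begin{equation}\label{eq:c4}
\begin{aligned}
A&\ge\frac{10\pi}9+\sigma(x)+2\pi\Bigl(x_b-\frac49\Bigr)-10\Bigl(\Pi_5(x,x_b)-\frac49\Bigr)\\
&\ge1.005/x+4.683x-0.474.
\end{aligned}
\end{equation}

In Cases 5 and 6, $y_1\le4/9$, and we take $y=y_1$. All active triangles are now simple. Each class $n\ne1$ contributes $w_n$, minus the overlap of its simple triangle if it has one. This contribution is non-negative. If $x_n>1/2$, it is at least $\sigma(x_n)$, by Lemma \ref{lem:overlap}(1), (2) and \eqref{eq:ear}.

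\smallskip\noindent{\sl Case 5: $t_1$ has type $(1,b,c)$.}
By (S2), we may assume that $b$ lies in no simple triangle. If $b\ne2$, then
$$A\ge\frac{10\pi}9+\sigma(x)+2\pi\Bigl(x_b-\frac49\Bigr)+4\pi\Bigl(\frac49-y\Bigr).$$
As $4\pi>10$ and $y\le\Pi_5(x,x_b)$, we recover \eqref{eq:c4}. If $b=2$, then $A\ge2\pi(1+x-2y)$. Here $y\le4/9$, and the coefficients $(1/16,3/8,3/8)$ give $y\le1/16+3x/4$. So $A\ge0.69+6.28x$ and $A\ge3.09+1.57x$. Since $x>1/2$, these imply the two required bounds.

\smallskip\noindent{\sl Case 6: $t_1$ does not involve class $1$.}
It involves some $b\ne1,2$, and the coefficients $(0.2,0.2,0.36)$ give $y\le0.4x+0.36x_b$. The function $\sigma$ is convex, with $\sigma(1/2)>0$ and $\sigma'(1/2)=2\pi-\kappa>0.72\pi$. So class $b$ contributes at least $\max\{0,0.72\pi(x_b-1/2)\}$. Using each of our two bounds on $y$ in turn, we get
\begin{equation}\label{eq:c6}
A\ge1.005/x+3.769x+0.126,\qquad A\ge1.005/x+6.283x-1.536.
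\end{equation}

\smallskip
Finally, the inequality $1.005/x+mx\ge2\sqrt{1.005m}$ gives the following lower bounds. The two entries in the last column come from the two inequalities of \eqref{eq:c6}, in order.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & \eqref{eq:c1} & \eqref{eq:c2} & \eqref{eq:c4} & \eqref{eq:c6}\\
\hline
$A-1.34x$ & 3.208 & 3.270 & 3.191 & 3.250\\
$A-3.206x$ & 1.977 & 1.964 & 1.962 & 1.981\\
\hline
\end{tabular}
\end{center}
This proves the theorem in every case.
\end{proof}

\section{The main theorems, and distance six}

\begin{proof}[Proof of Theorem \ref{thm:normalised}]
Suppose that some exceptional slope has length at least $L=\sqrt{7A}$. By Theorem \ref{thm:area}, $A\ge3.86$, so $L>5.19$. Theorem \ref{thm:length} gives $A\le R(x)^2/7$. This is a convex function of $x$, and
$$R(1/2)^2/7<3.850,\qquad R(2/3)^2/7<4.076,\qquad R(1)^2/7<5.143.$$
So it lies strictly below $3.19+1.34x$ on $[1/2,2/3]$, and strictly below $1.944+3.206x$ on $[2/3,1]$. This contradicts Theorem \ref{thm:area}.
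\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $M$ is not listed, then Theorem \ref{thm:normalised} and \eqref{eq:basic} give $\Delta(s_1,s_2)<7$. If $M$ is listed, Theorem \ref{thm:listed} leaves only $m009$ to consider. In suitable co-ordinates, its exceptional slopes are $\infty,-1,0,\dots,5$ \cite[Section 8]{LM}.
\end{proof}

We end with what these methods say about the part of Gordon's conjecture that remains open here.

\begin{theorem}\label{thm:six}
Suppose that $M$ is not $m003$, $m004$, $m006$ or $m009$, and has exceptional slopes with $\Delta(s_1,s_2)>5$. Then $\Delta(s_1,s_2)=6$. Moreover, either $e_2<1.12$, or $M$ is a Dehn filling of one of
$$s782,\ v2124,\ v2355,\ v2533,\ v2644,\ v2731,\ v3108,\ v3127,\ v3211,\ v3376.$$
\end{theorem}

\begin{proof}
The first statement follows from Theorem \ref{thm:main}. By Theorem \ref{thm:listed}, $M$ is not listed. If $A\le5.24$, then by \cite[Theorem 1.1]{GHMTY}, $M$ is a filling of one of the ten manifolds above or of one of six manifolds from Figure \ref{fig:list}, and the latter is excluded. If $A>5.24$, then \eqref{eq:basic} shows that one of the two slopes has length more than $5.607$. Theorem \ref{thm:length} gives $R(x)\ge5.607$. As $R$ is convex, with $R(1/2)<5.6$ and $R(0.8)=5.6$, we have $x>0.8$. Hence $e_2<1.12$.
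\end{proof}

\begin{thebibliography}{99}

\bibitem{Ada} C. Adams, {\sl The noncompact hyperbolic 3-manifold of minimal volume}, Proc. Amer. Math. Soc. 100 (1987).

\bibitem{Ago1} I. Agol, {\sl Bounds on exceptional Dehn filling}, Geom. Topol. 4 (2000).

\bibitem{Ago2} I. Agol, {\sl Bounds on exceptional Dehn filling II}, Geom. Topol. 14 (2010).

\bibitem{BGZ} S. Boyer, C. McA. Gordon and X. Zhang, {\sl Characteristic submanifold theory and toroidal Dehn filling}, arXiv:1104.3321.

\bibitem{CM} C. Cao and R. Meyerhoff, {\sl The orientable cusped hyperbolic 3-manifolds of minimum volume}, Invent. Math. 146 (2001).

\bibitem{Cra} T. Crawford, {\sl A stronger Gordon conjecture and an analysis of free bicuspid manifolds with small cusps}, PhD thesis, Boston College, 2018.

\bibitem{Dun} N. Dunfield, {\sl A census of exceptional Dehn fillings}, arXiv:1812.11940.

\bibitem{Ede} H. Edelsbrunner, {\sl The union of balls and its dual shape}, Discrete Comput. Geom. 13 (1995).

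\bibitem{EP} D. Epstein and R. Penner, {\sl Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988).

\bibitem{GHMTY} D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and A. Yarmola, {\sl Hyperbolic 3-manifolds of low cusp volume}, arXiv:2109.14570.

\bibitem{GMM1} D. Gabai, R. Meyerhoff and P. Milley, {\sl Mom technology and volumes of hyperbolic 3-manifolds}, Comment. Math. Helv. 86 (2011); arXiv:math/0606072.

\bibitem{GMM2} D. Gabai, R. Meyerhoff and P. Milley, {\sl Minimum volume cusped hyperbolic three-manifolds}, J. Amer. Math. Soc. 22 (2009).

\bibitem{Gor1} C. McA. Gordon, {\sl Dehn filling: a survey}, Knot theory (Warsaw, 1995), Banach Center Publ. 42 (1998).

\bibitem{Gor2} C. McA. Gordon, {\sl Boundary slopes of punctured tori in 3-manifolds}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem{HP} N. Hoffman and J. Purcell, {\sl Geometry of planar surfaces and exceptional fillings}, arXiv:1504.01471.

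\bibitem{Lac} M. Lackenby, {\sl Word hyperbolic Dehn surgery}, Invent. Math. 140 (2000).

\bibitem{LM} M. Lackenby and R. Meyerhoff, {\sl The maximal number of exceptional Dehn surgeries}, Invent. Math. 191 (2013). Numbering as in arXiv:0808.1176.

\bibitem{MP} B. Martelli and C. Petronio, {\sl Dehn filling of the ``magic'' 3-manifold}, Comm. Anal. Geom. 14 (2006).

\bibitem{Mat} S. Matveev, {\sl Algorithmic topology and classification of 3-manifolds}, Springer, 2003.

\bibitem{MT} J. Morgan and G. Tian, {\sl The geometrization conjecture}, Clay Math. Monographs 5, 2014.

\bibitem{Pen} R. Penner, {\sl The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. 113 (1987).

\bibitem{Spr} B. Springborn, {\sl Ideal hyperbolic polyhedra and discrete uniformization}, arXiv:1707.06848.

\end{thebibliography}
\end{document}
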